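\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bm}{\mathbf m}
\newcommand{\CH}{\mathcal H}
\newcommand{\CU}{\mathcal U}
\newcommand{\CD}{\mathcal D}
\newcommand{\LL}{\mathbb L}
\newcommand{\plainL}[1]{\textup{\textsf L}^{#1}}
\newcommand{\plainC}[1]{\textup{\textsf C}^{#1}}
\DeclareMathOperator{\iop}{{\sf Int}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Kernel of the density matrix]{The Coulombic one-particle density matrix has trivial kernel for fifty or more electrons}
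\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\psi$ be a bound state of an atom or a molecule with $N$ electrons. The eigenvalues of its one-particle density matrix are called occupation numbers, and it is an old question whether one of them can equal zero. We prove that this is impossible if $N\ge 50$: the occupied natural orbitals form a basis of $\plainL2(\R^3)$. The result holds for every eigenfunction and for all charges and positions of the nuclei, with no assumption of genericity, symmetry or decay.

The proof uses the logarithmic terms that appear in $\psi$ when several disjoint pairs of electrons coalesce simultaneously. They show that a vector in the kernel, multiplied by products of multipole potentials, is orthogonal to certain coalescence coefficients of $\psi$. These products resolve the electron--electron cusp.
\end{abstract}

\maketitle

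\section{Introduction}

A molecule with $N$ electrons, and with nuclei of charges $Z_l$ fixed at finitely many distinct points $X_l\in\R^3$, is described by the operator
\begin{equation}\label{eq:H}
\CH=-\Delta+V,\qquad V(\bx)=-\sum_{k=1}^N\sum_l\frac{Z_l}{|x_k-X_l|}+\sum_{1\le j<k\le N}\frac1{|x_j-x_k|},
\end{equation}
acting in $\plainL2(\R^{3N})$. Let $\psi\ne0$ be an eigenfunction, $(\CH-E)\psi=0$. Writing $\bx=(\hat\bx,x)$ with $x=x_N$, we associate with $\psi$ the \textit{one-particle density matrix}
\[
\gamma(x,y)=\int_{\R^{3N-3}}\overline{\psi(\hat\bx,x)}\,\psi(\hat\bx,y)\,d\hat\bx .
\]
The integral operator with this kernel factorizes:
\begin{equation}\label{eq:factor}
\iop(\gamma)=\Psi^*\Psi,\qquad (\Psi f)(\hat\bx)=\int_{\R^3}\psi(\hat\bx,x)f(x)\,dx .
\end{equation}
Its eigenvalues and eigenfunctions are the \textit{occupation numbers} and the \textit{natural orbitals} of P.-O. L\"owdin \cite{Low}. They tell us which one-electron functions are needed to build $\psi$, and with what weight.

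The positive part of the spectrum is well understood. G. Friesecke \cite{Fr} showed that $\iop(\gamma)$ has infinite rank for Coulombic ground states, see also M. Lewin \cite{Lew}. Under a decay assumption on $\psi$, A. V. Sobolev proved the bound $\lambda_k\lesssim k^{-8/3}$ and the corresponding asymptotics \cite{So1,So2}. For antisymmetric $\psi$ he obtained $\lambda_k\lesssim k^{-10/3}$ in \cite{So3}, and the asymptotics in that case are due to S. Fournais and Sobolev \cite{FS}.

These results do not say whether zero is an eigenvalue, that is, whether there is an orbital which $\psi$ does not use at all. The question matters in quantum chemistry. The absence of such orbitals is necessary for the density matrix to determine a non-local potential in T. Gilbert's functional theory \cite{Gil}, and it enters the justification of the extended Koopmans theorem \cite{MPL}. We refer to K. Giesbertz and R. van Leeuwen \cite{GL1} for an account of the problem. They settled it for two electrons in a harmonic well, where the variables separate. For the hydrogen molecule the numerical evidence has been read in both ways, see \cite{CP,GL2}. We know of no published proof for any eigenfunction of \eqref{eq:H} with $N\ge2$.

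Our main result answers the question for all but finitely many values of $N$.

\begin{thm}\label{thm:main}
Let $N\ge50$, and let $\psi\neq0$ be any eigenfunction of the operator \eqref{eq:H}. Then $\ker\iop(\gamma)=\{0\}$.
\end{thm}

\begin{cor}\label{cor:spin}
Let $N\ge 50$, and let $\psi$ be a bound state of $N$ electrons with spin. Then its spin-summed density matrix is injective on $\plainL2(\R^3)$. If $\psi$ has definite numbers $N_\uparrow,N_\downarrow\ge1$ of electrons of each spin, then the full density matrix is injective on $\plainL2(\R^3;\C^2)$.
\end{cor}

Indeed, each spin component of $\psi$ solves $(\CH-E)\psi=0$. The spin-summed density matrix is a positive combination of the operators \eqref{eq:factor} built from these components. In the second case the full matrix is block diagonal, and each of its two blocks contains the contribution of a non-zero component.

\begin{rem}
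\begin{enumerate}
\item Excited, embedded and threshold eigenvalues are all allowed.
\item Some restriction on $N$ is necessary. For $N=3$, suppose that $\psi$ is rotation invariant and odd under $\bx\mapsto-\bx$, like the atomic state $2p^3\,{}^4S$. If $f$ is radial, then $\Psi f$ is an odd rotation invariant function of two vectors, so $\Psi f=0$.
\item The number $50$ comes from the method, which uses $25$ disjoint pairs of electrons. We make no claim for smaller systems. In particular, the case of the hydrogen molecule is not settled here.
\end{enumerate}
\end{rem}

Let us describe the proof. Suppose that $\Psi f=0$. If we could multiply $f$ in this identity by rapidly oscillating functions, then the cusp of $\psi$ at $x=y$, where $y$ is another electron, would force $f=0$. We let the remaining electrons produce such multipliers. When two disjoint pairs coalesce simultaneously, $\psi$ acquires logarithmic terms. Isolating them, we can multiply $f$ by a multipole potential of arbitrarily high order, centred at one of the pairs. In return, $\psi$ is replaced by a coefficient $\beta$ of its expansion at the coalescence. After four such steps the multipliers form an algebra which contains bounded oscillating functions.

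It remains to show that $\beta$ still has a cusp. This is the main obstacle, since nothing is known a priori about the order to which $\psi$ vanishes at multiple coalescences. We overcome it by means of sixteen further pairs and of arbitrarily high powers of the logarithms.

Logarithms in Coulombic wave functions were found by V. Fock \cite{Fock} at three-particle coalescences. They are absent at the coalescence of a single pair \cite{FHOS09}. The first terms of the expansions in Sect.~\ref{sect:exp} go back to \cite{HOS}, and the passage from one scale to several is familiar from the theory of polyhomogeneous functions, see \cite{Maz}. Creating oscillations from products of harmonic functions is an idea of A. P. Calder\'on \cite{Cal}.

The paper is arranged as follows. Sect.~\ref{sect:exp} describes the expansions of $\psi$ at coalescence points. In Sect.~\ref{sect:pairs} we prove that the coefficients $\beta$ do not all vanish. The identities with multipoles are derived in Sect.~\ref{sect:mult}, and Theorem \ref{thm:main} is proved in Sect.~\ref{sect:proof}.

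We use the following conventions.

\textit{Bounds.} We write $X\lesssim Y$ if $X\le CY$ with a constant independent of the small parameters involved.

\textit{Log-homogeneous functions.} A function $u$ is \textit{log-homogeneous} of degree $d$ if $\sigma^{-d}u(\sigma\xi)$ is a polynomial in $\log\sigma$. The coefficient of $\log \sigma$ is denoted by $\LL u$, so that $u(\sigma\,\cdot\,)=\sigma^d\sum_j(\log\sigma)^j\LL^ju/j!$.

\textit{Harmonics.} A \textit{harmonic} of degree $l$ is a homogeneous harmonic polynomial of degree $l$. The \textit{null cone} is the set $\{r\in\C^3:r\cdot r=0\}$. It is irreducible, and a non-zero harmonic polynomial on $\R^3$ cannot vanish on it.

\section{Expansions of $\psi$}\label{sect:exp}

\subsection{One scale}
We call the sets $\{x_j=x_k\}$ and $\{x_k=X_l\}$ \textit{coalescence planes}, and their intersections \textit{strata}. For a stratum $\Sigma$, let $\Sigma^\circ$ be the connected set obtained by removing from $\Sigma$ the planes that do not contain it. The particles that coincide on $\Sigma$ form \textit{clusters}. Use orthogonal coordinates $(\xi,\eta)$, where $\eta\in\Sigma$ and $\xi=(\xi_1,\dots,\xi_n)$ consists of the internal coordinates of the clusters. Near $\Sigma^\circ$ we have
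\begin{equation}\label{eq:split}
\CH-E=\sum_ih_i+\CU,\qquad h_i=-\Delta_{\xi_i}+V_i(\xi_i),\qquad \CU=U(\xi,\eta)-\Delta_\eta-E .
\end{equation}
Here $V_i$ is homogeneous of degree $-1$. The function $U$ is analytic, and it is a sum of terms each of which depends on at most two of the $\xi_i$. Let $W(\xi)$ be the sum of the moduli of all Coulomb terms in $\sum V_i$. Then
\begin{equation}\label{eq:kato}
\int_{|\xi'|<t}W(\xi')\,|\xi-\xi'|^{2-\dim\xi}\,d\xi'\lesssim t .
\end{equation}

Expanding in spherical harmonics and solving the resulting Euler equations, we obtain a right inverse $G$ of $-\Delta$ on log-homogeneous functions of integer degree $\ge-1$. In the resonant case we take the solution without a logarithm-free term. The operator $G$ raises the degree by two and the power of the logarithm by at most one. It commutes with rotations and preserves polynomials. By \eqref{eq:kato}, $Gs$ is locally bounded if $|s|\lesssim W$ locally. In $\R^3$ it maps $|r|^{-1}\C[r,|r|]$ into $\C[r,|r|]$.

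\begin{lem}\label{lem:one}
There are locally bounded functions $\psi_d(\xi,\eta)$, log-homogeneous of degree $d$ in $\xi$ and analytic in $\eta\in\Sigma^\circ$, such that $\psi=\sum_{0\le d<K}\psi_d+O(|\xi|^{K-1/2})$ for every $K$. They are not all zero.

Let $\by\in\R^{3N}$ and $\delta\in(0,1]$, and suppose that each coalescence plane either contains $\by$ or lies at distance $\gtrsim\delta$ from it. Then for bounded $\omega\in\R^{3N}$ and $\sigma\in(0,1]$,
\begin{equation}\label{eq:ray}
\psi(\by+\delta\sigma\omega)=\sum_{0\le j\le d<K}c_{dj}\,\sigma^d(\log\sigma)^j+O(\sigma^{K-1/2}).
\end{equation}
The numbers $c_{dj}$ and the implicit constant are $\lesssim\|\psi\|_{\plainL2(B(\by,C))}$, uniformly in $\by,\delta,\omega$.
\end{lem}

\begin{proof}
Rescaling by $\delta$ about $\by$ multiplies the charges by $\delta\le1$ and makes $U$ uniformly analytic. Hence it suffices to consider $\delta=1$, and all constants below are uniform.

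The potentials $V_i$ commute with $\partial_\eta$ and, by Hardy's inequality, are infinitesimally bounded relative to $\Delta$. The usual proof of analytic regularity, applied to the $\eta$-derivatives only, therefore gives $\|\partial^m_\eta\psi\|\le C^{|m|+1}m!\,\|\psi\|$ in local $\plainL2$-norms; this is the argument of \cite{FHOS04}. Thus $\psi$ extends holomorphically in $\eta$. The extension solves the continued equation, and so it is bounded by the subsolution estimate for Kato class potentials \cite[Sect.~C.1]{Sim}.

Suppose that $\psi_0,\dots,\psi_{K-1}$ have been constructed and that $w=\psi-\sum_{d<K}\psi_d=O(|\xi|^{K-1/2})$. By Cauchy's estimates, $\CU w$ satisfies the same bound on a slightly smaller complex neighbourhood. Hence $-\Delta_\xi w=s+\tilde s$, where $s$ is log-homogeneous of degree $K-2$ (and $s=0$ if $K=0$), while $|\tilde s|\lesssim W|\xi|^{K-1/2}$. The root mean square of $\tilde s$ over $|\xi|<t$ is $O(t^{K-3/2})$. Since $K+1/2$ is not an integer, separation of variables gives a harmonic polynomial $P$ such that the root mean square of $w-Gs-P$ is $O(t^{K+1/2})$. By \eqref{eq:kato} this bound holds pointwise, and by the bound on $w$ the polynomial $P$ is homogeneous of degree $K$. Put $\psi_K=Gs+P$. Taylor expansion in $\eta$ now gives \eqref{eq:ray}.

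Finally, a solution of a many-body Schr\"odinger equation with one- and two-body potentials in $\plainL{p}_{\rm loc}(\R^3)$, $p>2$, which vanishes to infinite order at a point, is zero \cite[Sect.~1.2]{Gar}. So some $\psi_d$ is non-zero.
\end{proof}

\subsection{Several scales}
Let $\sigma\in(0,\sigma_0]^k$. Put $\delta_i=\sigma_i\sigma_{i+1}\cdots\sigma_k$, $\delta_{k+1}=1$, and $\by_i=\by+\sum_{j>i}\delta_j\omega_j$ with bounded vectors $\omega_j$.

\begin{lem}\label{lem:multi}
Suppose that for $i=1,\dots,k$ each coalescence plane either contains $\by_i$ or lies at distance $\gtrsim\delta_{i+1}$ from it. Then for every $K$ the function $g(\sigma)=\psi(\by_0)$ is a finite sum of terms
\[
\prod_{i\in I}\sigma_i^{d_i}(\log\sigma_i)^{j_i}\cdot g_{I,d,j}\big((\sigma_i)_{i\notin I}\big),\qquad g_{I,d,j}=O\Big(\prod_{i\notin I}\sigma_i^{K+1/2}\Big),
\]
where $I\subset\{1,\dots,k\}$ and $0\le d_i\le K$. The bounds are uniform as in Lemma \ref{lem:one}.
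\end{lem}

\begin{proof}
Let $\mathsf D_i$ be the substitution $\sigma_i\mapsto\sigma_i/2$, and let $p(t)=\prod_{d<K'}(t-2^{-d})^{d+1}$. By \eqref{eq:ray} at the point $\by_i$ we have $p(\mathsf D_i)g=O(\sigma_i^{K'-1/2})$, uniformly in the other variables. The $\mathsf D_i$ commute, so for large $K'$ and every non-empty $I$,
\[
\prod_{i\in I}p(\mathsf D_i)\,g=O\big(\min_{i\in I}\sigma_i^{K'-1/2}\big)=O\Big(\prod_{i\in I}\sigma_i^{K+1/2}\Big).
\]
Along a geometric progression with ratio $1/2$, a solution of $p(\mathsf D)u=O(\sigma^{K+1/2})$ is a combination of the functions $\sigma^d(\log\sigma)^j$, $d\le K$, up to $O(\sigma^{K+1/2})$. The coefficients and the remainder depend linearly and boundedly on the initial values and on the right-hand side. Apply this in each variable. The coefficients can be extracted in any order, so by \eqref{eq:ray} they do not depend on the choice of progressions.
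\end{proof}

We use two consequences. First, expansions in different scales commute. Secondly, \textit{separate bounds imply a joint bound}: if $g=O(\sigma_i^{d_i}|\log\sigma_i|^{j_i})$ for each $i$ when the other variables are fixed, then $|g|\lesssim\prod_i\sigma_i^{d_i}|\log\sigma_i|^{j_i}$. Both statements remain true after multiplication by smooth functions and integration over the $\omega_j$.

\subsection{Structure of the terms}\label{sect:words}
Suppose that an orthonormal frame $\mathbf e_1,\mathbf e_2,\mathbf e_3$ is attached to some of the clusters, and put $\nu=\mathbf e_1+i\mathbf e_2$. A function has \textit{weight} $m$ in such a cluster if it transforms like $(\nu\cdot r)^m$ when the whole cluster is rotated about $\mathbf e_3$. Borrowing a term from field theory, we call the degree minus the sum of the weights the \textit{twist}. Polynomials have twist $\ge0$, with equality only for polynomials in the $\nu$-components. A lower bound on the twist of a series refers to all of its terms.

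For a set $B$ of clusters put $V_B=\sum_{i\in B}V_i$. The series $G_B=\sum_{k\ge0}(-GV_B)^kG$, acting in the variables $\xi_i$, $i\in B$, is a formal right inverse of $\sum_{i\in B}h_i$. Define $\Omega_i$ on polynomials in $\xi_i$ by
\[
\Omega_i(G^kY)=G_{\{i\}}^k\big(Y-G_{\{i\}}V_iY\big),\qquad Y\ \text{a harmonic},\ k\ge0 .
\]
Then $\Omega_i$ commutes with rotations of the cluster, $\Omega_ip=p+{}$terms of higher degree, and
\begin{equation}\label{eq:intertw}
h_i\Omega_i=\Omega_i(-\Delta).
\end{equation}
We write $\Omega$ for tensor products of the $\Omega_i$. A \textit{word of type $B$} is a series $c(\eta)\,u\otimes\Omega p$. Here $u$ is a series of log-homogeneous functions of $(\xi_i)_{i\in B}$, and $p$ is a polynomial in the remaining $\xi_i$. A word is the image under $\sum h_i$ of
\begin{equation}\label{eq:solve}
c\sum_{k\ge0}G_B^{k+1}u\otimes\Omega\Delta^kp\quad\text{if }B\ne\varnothing,\qquad c\,\Omega Gp\quad\text{if }B=\varnothing .
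\end{equation}

A \textit{step} is the following operation on a word. Apply $-\CU$, expanding $U$ in its Taylor series. Whenever a monomial $q(\xi_i)$ with $i\notin B$ occurs, write
\[
q\,\Omega_ip=\Omega_i(qp)+[q,\Omega_i]p,
\]
and in the second term adjoin $i$ to $B$. Then apply \eqref{eq:solve} to each of the resulting words.

\begin{lem}\label{lem:words}
The series $\sum\psi_d$ is the sum of words $\Omega P_d$, where $P_d$ is a harmonic of degree $d$ with coefficients depending on $\eta$, and of all the words obtained from them in finitely many steps. A word of type $B$ obtained in $v$ steps satisfies
\begin{equation}\label{eq:twist}
|B|\le2v,\qquad \textup{twist}\ge2v+|B| .
\end{equation}
The same holds for every formal solution of $(\sum h_i+\CU)u=0$ with locally bounded log-homogeneous terms.
\end{lem}

\begin{proof}
The lowest term of a formal solution is a locally bounded log-homogeneous harmonic function, so it is a harmonic $P_d$. The sum of $\Omega P_d$ and all its descendants is a formal solution with the same lowest term. Subtract it and repeat. A step adjoins at most two clusters, and each commutator $[q,\Omega_i]p$ exceeds $qp$ in degree and in twist by at least one. Formula \eqref{eq:solve} adds at least two.
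\end{proof}

In particular, each $\psi_d$ is a finite sum of products $c(\eta)u(\xi)$, where $c$ is analytic and the rotations of any one cluster generate from $u$ a finite-dimensional space. Suppose that the cluster $i$ is a pair, and that $i\notin B$ or $B=\{i\}$. Then the terms of a word of type $B$ are polynomials in $\xi_i$ and $|\xi_i|$.

\section{Simultaneous coalescence of pairs}\label{sect:pairs}

\subsection{The coefficients $\beta_\bm$}
Fix $25$ disjoint pairs of electrons. The ninth consists of $x=x_N$ and another electron $y$. The electrons of the $j$-th pair are placed at $R_j\pm r_j/\sqrt2$, so that $h_j=-\Delta_j+\alpha|r_j|^{-1}$, where $\Delta_j=\Delta_{r_j}$ and $\alpha=2^{-1/2}$. We call $R_j$ the \textit{centres}. Let $\Sigma_p=\{r_1=\dots=r_p=0\}$. Given frames, put $z_j=\nu_j\cdot r_j$. By Lemma \ref{lem:words}, the part of twist zero in the expansion of $\psi$ at $\Sigma_p$ has the form
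\[
\sum_{\bm\in\N_0^p}\beta_\bm\,z^\bm ,
\]
with functions $\beta_\bm$ analytic on $\Sigma_p^\circ$. The value of $p$ is shown by the length of $\bm$, and $\beta=\psi$ for $p=0$. The goal of this section is the following result.

\begin{thm}\label{thm:nonvan}
There are frames and an index $\bm\in\N_0^9$ such that $\beta_\bm\not\equiv0$.
\end{thm}

\subsection{One pair}
For a pair we have $\Omega p=p+\alpha|r|Sp+\dots$, where $S$ multiplies $|r|^{2n}Y$, with $Y$ a harmonic of degree $l$, by a number $s_{n,l}$. By \eqref{eq:intertw},
\begin{equation}\label{eq:rec}
(2n+1)(2n+2l+2)\,s_{n,l}=1+2n(2n+2l+1)\,s_{n-1,l}.
\end{equation}
Define
\[
\kappa_{n,l}=(s_{n,l}-s_{n,l+2})\frac{\Gamma(n+l+4)}{\Gamma(n+l+3/2)},\qquad w_{n,l}=\kappa_{n,l}\frac{\Gamma(n+3/2)}{n!}.
\]

\begin{lem}\label{lem:kappa}
We have $\kappa_{n,l}>0$, and $\kappa_{n,l}/\kappa_{0,l}\to1$ as $l\to\infty$. There is a constant $c>0$ such that $\kappa_{n+1,l}\ge(1+c(n+l)^{-1})\kappa_{n,l}$ for all $n\geq0$, $l\ge1$.
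\end{lem}

\begin{proof}
By \eqref{eq:rec}, $s_{n,l}>0$ and $2l\,s_{n,l}\to1$ as $l\to\infty$. The numbers
\[
D_n=(2n+2l+3)s_{n,l}-(2n+2l+4)s_{n,l+1}
\]
satisfy $(2n+1)(2n+2l+2)D_n=1+2n(2n+2l+3)D_{n-1}$. Hence $D_n=(2l+2)^{-1}$ by induction, that is,
\begin{equation}\label{eq:contig}
s_{n,l}-s_{n,l+1}=\frac{s_{n,l+1}+(2l+2)^{-1}}{2n+2l+3}.
\end{equation}
This gives the first two claims. Iterating the identity for $D_n$, we find that
\[
(2n+2l+3)s_{n,l}=\sum_{j\ge l}\frac1{2j+2}\prod_{i=l}^{j-1}\frac{2n+2i+4}{2n+2i+5},
\]
which increases with $n$. By \eqref{eq:contig}, so does $(2n+2l+3)^2(s_{n,l}-s_{n,l+2})$. With $\mu=n+l$ it follows that
\[
\frac{\kappa_{n+1,l}}{\kappa_{n,l}}\ge\frac{(\mu+4)(\mu+3/2)}{(\mu+5/2)^2}=1+\frac{2\mu-1}{(2\mu+5)^2}.\qedhere
\]
\end{proof}

\subsection{Two pairs}
The interaction of the pairs $i$ and $j$ is even in $r_i$ and in $r_j$. The lowest term of its Taylor series that involves both variables is
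\[
Q_{ij}=\tfrac14(r_i\cdot\nabla)^2(r_j\cdot\nabla)^2|R|^{-1},\qquad R=R_i-R_j .
\]
It is non-zero, harmonic in $r_i$ and in $r_j$, and homogeneous of degree $-5$ in $R$. On polynomials in $(r_i,r_j)$ define the operator
\begin{equation}\label{eq:T}
T_{ij}=\alpha^2\sum_{q\ge0}\LL\,\Delta^{-q-1}\,|r_i||r_j|\,\big[[Q_{ij},S_i],S_j\big]\,\Delta^q,
\end{equation}
where $\Delta=\Delta_i+\Delta_j$ and $\Delta^{-1}=-G$. It raises the degree by $8$ and commutes with $\Delta$. We now compute it.

Denote the two variables by $r,r'$. In front of a harmonic $Y(r)$ of degree $l$ we use the radial functions
\[
e_a=\frac{|r|^{2a}}{4^a\,\Gamma(a+1)\Gamma(a+l+3/2)},\qquad\text{so that}\quad\Delta(e_aY)=e_{a-1}Y .
\]
The functions $e'_b$ in front of $Y'(r')$ are defined in the same way. We claim that for $a,b\in\frac12+\N_0$,
\begin{equation}\label{eq:log}
\LL\,\Delta^{-q-1}(e_ae'_b\,YY')=c_0\sum_{j+j'=a+b+q+1}\frac{\Gamma(j-a)\Gamma(j'-b)}{q!}\,e_je'_{j'}\,YY',
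\end{equation}
where $j,j'\in\N_0$ and $c_0\ne0$ is an absolute constant. Indeed, if $\hat u$ is homogeneous of degree $-6-d$ on $\R^6\setminus\{0\}$, then $\LL u=-(2\pi)^{-6}\int_{\mathbb S^5}\hat u(k)(ik\cdot\xi)^d/d!$, see \cite[Sect.~7.1]{Hor}. Moreover,
\begin{gather*}
\widehat{e_aY}(k)=-8\sqrt\pi\,\sin(\pi a)\,(-2i)^l|k|^{-2a-2l-3}Y(k),\\
\int_{\mathbb S^2}e^{it\omega\cdot r}Y(\omega)\,d\omega=2\pi^{3/2}(it/2)^l\sum_{j\ge0}(-t^2)^je_jY(r).
\end{gather*}
What remains of the integral over $\mathbb S^5$ is the analytically continued beta integral $\frac12B(j-a,j'-b)$. The signs combine to $(-1)^{a+b}\sin\pi a\,\sin\pi b=-1$. This proves \eqref{eq:log}. In particular, $T_{ij}$ maps polynomials to polynomials.

The operator $T_{ij}$ raises each of the degrees $l,l'$ of the harmonics by at most two. Its \textit{top part}, which raises both by two, is a product of an angular and a radial map. The angular map sends $YY'$ to the part of $Q_{ij}YY'$ that is harmonic in each variable. On the product of the null cones this is multiplication by $Q_{ij}$, so it is injective.

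For one pair and a harmonic $Q$ of degree two, the top part of $|r|[Q,S]$ sends $e_n$ to $2w_{n,l}\,e_{n+1/2}$. By \eqref{eq:T} and \eqref{eq:log}, the radial map is therefore a non-zero absolute constant times
\begin{equation}\label{eq:tau}
\begin{gathered}
\tau_{l,l'}(e_ne'_{n'})=\sum_{j+j'=n+n'+2}A^l_{jn}A^{l'}_{j'n'}\,e_je'_{j'},\\
A^l_{jn}=\sum_{u=0}^nw_{n-u,l}\,\frac{\Gamma(j-n+u-1/2)}{u!}.
\end{gathered}
\end{equation}
We regard $\tau_{l,l'}$ as an operator on the span of the symbols $e_ne'_{n'}$, graded by $n+n'$. The kernel of $\Delta$ in this space is spanned by $H_n=\sum_j(-1)^je_{n-j}e'_j$. Only the term $q=0$ of \eqref{eq:T} acts on $H_n$, and the reflection formula gives
\begin{equation}\label{eq:tauH}
\tau_{l,l'}H_n=-\pi\sum_{j=0}^nw_{j,l}\,w_{n-j,l'}\;H_{n+2}\ne0 .
\end{equation}
Since $\tau_{l,l'}$ commutes with the locally nilpotent operator $\Delta$, it is injective.

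Write $\tau^{(k)}_{l,l'}=\tau_{l+2k-2,\,l'+2k-2}\cdots\tau_{l+2,l'+2}\,\tau_{l,l'}$, and let $\ev$ select the coefficient of $e_0$.

\begin{lem}\label{lem:clock}
Fix $l$ and $D$. If $l'$ is sufficiently large, then the maps $\ev\tau^{(k)}_{l,l'}$, $k\ge0$, have no common kernel on elements of degree $\le D$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:kappa}, $\tau_{l,l'}/\kappa_{0,l'}$ converges as $l'\to\infty$. The limit $\tau_{l,\infty}$ is obtained by replacing $w_{n,l'}$ with $\Gamma(n+3/2)/n!$. The space is finite-dimensional, so finitely many values of $k$ decide the claim, and it is stable under small perturbations. Thus it suffices to consider $l'=\infty$.

By the Chu--Vandermonde identity, $A^\infty_{jn}=\Gamma(\frac32)\Gamma(j-n-\frac12)\binom jn$. Identify $e'_j$ with $t^j/j!$. Then \eqref{eq:tau} shows that $\tau_{l,\infty}$ commutes with multiplication by $t$. By \eqref{eq:tauH},
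\[
\tau_{l,\infty}H_n=-2\pi\frac{(n+2)!}{n!}\,c_{n,l}H_{n+2},\qquad c_{n,l}=\int_0^1b_n(s)\sqrt{s(1-s)}\,ds,
\]
where $b_n(s)=\sum_j\binom njs^j(1-s)^{n-j}\kappa_{j,l}$. Let $l\ge1$. By Lemma \ref{lem:kappa}, the function $b_n$ is increasing, and $b_{n+1}-b_n\ge c(n+l)^{-1}s\,b_n$. Chebyshev's integral inequality now gives
\begin{equation}\label{eq:growth}
c_{n+1,l}\ge\Big(1+\frac c{2(n+l)}\Big)c_{n,l}.
\end{equation}
The elements $t^{d-n}H_n$, $0\le n\le d$, form a basis in degree $d$, and
\[
\ev\tau^{(k)}_{l,\infty}(t^{d-n}H_n)=(-2\pi)^k\,t^{d+2k}\,\frac{(-1)^n}{n!}\prod_{i<k}c_{n+2i,\,l+2i}.
\]
By \eqref{eq:growth}, the ratio of the products for $n+1$ and for $n$ tends to infinity with $k$. Hence in any non-trivial linear combination the term with the largest $n$ eventually dominates.
\end{proof}

\subsection{Three pairs}
Let $\Pi_j$ denote the restriction of a polynomial to the null cone in the variable $r_j$.

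\begin{lem}\label{lem:three}
For any three pairs $a,b,c$ with distinct centres, the maps $\Pi_aT_{ab}^kT_{bc}^{k'}$, $k,k'\ge0$, have no common kernel on polynomials in $(r_a,r_b,r_c)$.
\end{lem}

\begin{proof}
Decompose a non-zero polynomial according to the degrees $(l_a,l_b,l_c)$ of the harmonics, and take a component with the largest $l_a+l_b+l_c$. The component $(l_a+2k,l_b+2k+2k',l_c+2k')$ of the image comes from it alone, and only through the top parts. The angular maps are injective, and $\Pi_a$ acts on the radial factor as $\ev$. It remains to treat a non-zero radial polynomial $p$ in three variables, of degree $\le D$, say.

Let $p'=\tau^{(k')}_{l_b,l_c}p$. Then $p'\ne0$, its degree in $a$ is at most $D$, and $(\Delta_b+\Delta_c)^{D+1}p'=0$. The last equation forces $p'$ to contain a term of degree $\le D$ in $b$. Hence the lowest homogeneous part of $p'$ with respect to $(a,b)$ has degree $\le2D$, whatever $k'$ is. Choose $k'$ so large that Lemma \ref{lem:clock} applies with $l=l_a$, $l'=l_b+2k'$ and $2D$. The map $\ev\tau^{(k)}_{l,l'}$ is homogeneous, so $\ev\tau^{(k)}_{l,l'}p'\ne0$ for some $k$.
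\end{proof}

\subsection{Proof of Theorem \ref{thm:nonvan}}
Let $P=P(r_1,\dots,r_{25};\eta)$ be the lowest term of the expansion of $\psi$ at $\Sigma_{25}$ that does not vanish identically. It is a harmonic of some degree $d_0$, and it is non-zero for a dense set of $\eta$. Put
\[
T^{(n)}=\sum_{i<j\le n}T_{ij}.
\]
Suppose that $\beta_\bm\equiv0$ for all frames and all $\bm\in\N_0^9$. We first show that for all $k_{10},\dots,k_{25}\ge0$,
\begin{equation}\label{eq:nested}
\Pi_1\cdots\Pi_9\,(T^{(10)})^{k_{10}}(T^{(11)})^{k_{11}}\cdots(T^{(25)})^{k_{25}}P=0 .
\end{equation}

For $9\le n\le25$ expand $\psi$ by Lemma \ref{lem:multi} in the regime
\[
|(r_1,\dots,r_n)|\ll|r_{n+1}|\ll\dots\ll|r_{25}|\ll1 .
\]
We obtain a formal solution \textit{of level $n$}. Its terms are locally bounded in the inner variables $r_1,\dots,r_n$, and they are log-homogeneous in $(r_1,\dots,r_j)$ for each $j\ge n$. Let $\LL_j$ be the operator $\LL$ in these variables. It commutes with the formally expanded operator $\CH$, and so it maps formal solutions to formal solutions. Re-expanding each term takes us from level $n$ to level $n-1$. This operation commutes with $\LL_j$, $j\ge n$, preserves the total degree, and does not change polynomials. We need the following fact.

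\smallskip
\textit{Let $u$ be a formal solution of level $n$ with no terms of total degree $<d$, whose part of total degree $d$ is a harmonic $P'$. Then $\LL_nu$ has no terms of total degree $<d+8$, and its part of total degree $d+8$ is the harmonic $T^{(n)}P'$.}
\smallskip

To see this, apply Lemma \ref{lem:words} to the first $n$ pairs, with the outer variables included in the coefficients and their operators $h_j$ included in $\CU$. No step lowers the total degree, so all the initial words have total degree $\ge d$. A step which adjoins one pair raises the total degree by at least $2+1+2=5$. A step which adjoins two pairs raises it by at least $4+2+2=8$. Words with $|B|\le1$ are polynomials in the $r_i$ and $|r_i|$, $i\le n$, and $\LL_n$ annihilates them.

Hence only words of type $\{i,j\}$ matter up to total degree $d+8$. They begin in that degree with a function $u_{ij}$, polynomial in the other pair variables, such that
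\[
\sum_{k=1}^{25}\Delta_k\,u_{ij}=\alpha^2|r_i||r_j|\,\big[[Q_{ij},S_i],S_j\big]P' .
\]
Since $P'$ is harmonic, one solution of this equation is given by the right-hand side of \eqref{eq:T}, without $\LL$, applied to $P'$. It differs from $u_{ij}$ by a harmonic. Thus $\LL_nu_{ij}=T_{ij}P'$, as claimed.

Apply this fact repeatedly for $n=25,24,\dots,10$. At level $9$ we find that the part of total degree $d_0+8\sum k_n$ in $\LL_{10}^{k_{10}}\cdots\LL_{25}^{k_{25}}\psi$ is the polynomial $(T^{(10)})^{k_{10}}\cdots(T^{(25)})^{k_{25}}P$. By assumption, $\psi$ has no terms of twist zero with respect to $(r_1,\dots,r_9)$, for any frames. Further expansions and the operators $\LL_n$ preserve this property. For a polynomial it means vanishing on the product of the nine null cones. This proves \eqref{eq:nested}.

It now suffices to find centres for which the maps in \eqref{eq:nested} have no common kernel on harmonics of degree $d_0$. Indeed, this is an open condition, so $P$ would vanish on an open set. For $j=1,\dots,8$ put $b=8+2j$ and $c=9+2j$. Fix distinct $R_1,\dots,R_9$ and a unit vector $\mathbf e$, and let
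\[
R_b=R_j+\varepsilon^b\mathbf e,\qquad R_c=R_b+\varepsilon^c\mathbf e .
\]
Among the first $n\geq10$ centres exactly one distance equals $\varepsilon^n$, and all the others are $\gtrsim\varepsilon^{n-1}$. Therefore $\varepsilon^{5b}T^{(b)}\to T_{jb}$ and $\varepsilon^{5c}T^{(c)}\to T_{bc}$ as $\varepsilon\to0$, where the limits are taken with $R=\mathbf e$. After normalization, the maps in \eqref{eq:nested} converge to
\[
\Pi_9\otimes\bigotimes_{j=1}^8\Pi_jT_{jb}^{k_b}T_{bc}^{k_c}.
\]
The map $\Pi_9$ is injective on harmonics, because the lowest part of a harmonic with respect to $r_9$ is harmonic in $r_9$. The other eight factors act on disjoint triples of variables, and each of these families has trivial common kernel by Lemma \ref{lem:three}. Hence the limit maps have no common kernel on harmonics of degree $d_0$. The same is then true for small $\varepsilon$, which is the required contradiction. \qed

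\section{Identities with multipoles}\label{sect:mult}

\subsection{Main identity}
From now on we fix frames as in Theorem \ref{thm:nonvan}, and a function $f\in\plainL2(\R^3)$ with $\Psi f=0$. Let $p\le8$ be even. We write the points of $\Sigma_p$ as $(x,\eta)$. Here $\eta$ consists of the centres $R_1,\dots,R_p$ and the \textit{free} electrons, that is, those different from $x$ and not in the first $p$ pairs. The nuclei, the centres and the free electrons are the \textit{marked points}. Define the multipoles
\[
M_{j,k}(x)=\frac{\big(\overline{\nu_j}\cdot(x-R_j)\big)^k}{|x-R_j|^{2k+1}} .
\]

The part $U^{(0)}$ of twist zero in the Taylor series of $U$ is obtained by substituting $r_j=z_j\overline{\nu_j}/2$. The interaction of $x$ with the pair $j$ contributes $\sum_kc_kM_{j,k}(x)z_j^k$, with $c_k>0$. The interaction of two pairs contributes $\sum_{k,k'}u_{kk'}(R_i-R_j)z_i^kz_j^{k'}$. Both sums run over even indices. The function $u_{22}$ is a multiple of $(\overline{\nu_i}\cdot\nabla)^2(\overline{\nu_j}\cdot\nabla)^2|R|^{-1}$. It is not identically zero, since the symbol of this derivative does not vanish on the null cone.

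Let $\mathcal W_p$ be the set of those $\eta$ for which the marked points are distinct and $u_{22}(R_{2j-1}-R_{2j})\ne0$ for $2j\le p$. It is open and has full measure. Let $F=\prod_{j\le p}F_j$, where each $F_j$ is either $1$ or one of the $M_{j,k}$. For $\varphi\in\plainC\infty_0(\mathcal W_p)$ put
\begin{equation}\label{eq:Lambda}
\langle\Lambda(F\beta_\bm),\varphi\rangle=\lim_{\varepsilon\to0}\iint_{\min_j|x-R_j|>\varepsilon}f(x)\,F\,\beta_\bm(x,\eta)\,\varphi(\eta)\,dx\,d\eta .
\end{equation}
The existence of the limit is shown in Lemma \ref{lem:limit} below.

\begin{thm}\label{thm:mult}
Let $\bm\in\{0,\dots,\mu\}^8$, and let $k_1,\dots,k_4>\mu+2$ be even. Then
\[
\Lambda(M_{1,k_1}M_{3,k_2}M_{5,k_3}M_{7,k_4}\,\beta_\bm)=0 .
\]
\end{thm}

The proof goes from $p$ to $p+2$. We call the pairs $1,\dots,p$ \textit{old}, and the pairs $a=p+1$, $b=p+2$ \textit{new}.

\subsection{The first non-elementary terms}
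A function is \textit{elementary} if it is a finite sum of terms $u$, each of which has the following property for $j=a$ or for $j=b$: the function $|r_j|u$ is a polynomial in $r_j,|r_j|$, with coefficients depending on the other variables. Put
\[
\Theta_{nn'}=G\big(|r_a||r_b|\,z_a^nz_b^{n'}\big),\qquad g=(h_a+h_b)\psi .
\]

\begin{lem}\label{lem:g}
\begin{enumerate}
\item At a stratum where one of $a,b$ is a cluster and the other is part of a cluster, the terms of $g$ of twist $<2$ have the above property with respect to the former.
\item At a stratum where $a$ and $b$ are both clusters, the terms of $g$ of twist $<4$ are elementary.
\item At $\Sigma_{p+2}$, the part of $g$ of twist $4$ equals, up to elementary terms,
\begin{equation}\label{eq:g4}
\sum_{\bm,n,n'}\big(c_{\bm,n,n'}(x,\eta)+U^{(0)}\tilde\beta_{\bm,n,n'}\big)z^\bm\,\Theta_{nn'},
\end{equation}
with some functions $c_{\bm,n,n'}$, where $\bm\in\N_0^p$ and
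\begin{equation}\label{eq:tilde}
\tilde\beta_{\bm,n,n'}=\alpha^2\sum_{k,k'\ge2}u_{kk'}\,(s_{0,n-k}-s_{0,n})(s_{0,n'-k'}-s_{0,n'})\,\beta_{\bm,n-k,n'-k'} .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The operator $h_a+h_b$ lowers the twist by at most two. By \eqref{eq:twist}, terms of $\psi$ of twist $\le3$ come from words with $|B|\le1$. This gives (1).

In cases (2) and (3) let $\chi$ be the sum of all words of type $\{a,b\}$. By \eqref{eq:twist}, words with $|B|\ge3$ have twist $\ge7$. Hence the terms of $\psi-\chi$ of twist $\le6$ are polynomials in $r_a,|r_a|$ or in $r_b,|r_b|$. Up to elementary terms and terms of twist $\ge5$, the equation for $\psi$ therefore gives
\begin{equation}\label{eq:chi}
g\equiv(h_a+h_b)\chi\equiv-\sum_{i\ne a,b}h_i\chi-\CU\chi .
\end{equation}

Consider a word $c\,u\otimes\Omega p$ in $\chi$, and the step at which its type became $\{a,b\}$. Before \eqref{eq:solve} was applied, the factor depending on $r_a,r_b$ had twist $\ge2$. Twist $2$ occurs only if both pairs were adjoined at this step, and only through the terms
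\[
[z^k,\Omega]z^n=\alpha(s_{0,n}-s_{0,n+k})|r|z^{n+k}+\dots .
\]
Each application of \eqref{eq:solve} raises the twist of this factor by at least two. So $u$ has twist $\ge4$, and its terms of twist $4$ are combinations of the $\Theta_{nn'}$. The operators $h_i$, $i\neq a,b$, change only $p$, by \eqref{eq:intertw}. Thus \eqref{eq:chi} implies (2).

At $\Sigma_{p+2}$ the terms of $\chi$ of total twist $4$ arise in one step from $\sum\beta_{\bm,n,n'}z^\bm z_a^nz_b^{n'}$. Their sum is $-\sum\tilde\beta_{\bm,n,n'}z^\bm\Theta_{nn'}$. Substituting this into \eqref{eq:chi} we obtain (3).
\end{proof}

Let $t=|r_a|$ and $t'=|r_b|$, and put $\CD=\partial_t^K\partial_{t'}^K\,tt'$, where the derivatives are radial. For large $K$ this operator annihilates any given finite set of elementary functions. We denote its transpose by $\CD^{\sf T}$.

\begin{lem}\label{lem:test}
Let $m'<k\le m$, and let $K$ be arbitrary. There is a function $\theta=\CD^{\sf T}\theta_0$, with $\theta_0\in\plainC\infty_0((\R^3\setminus\{0\})^2)$ of weights $(-m,-m')$, such that
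\[
\int\theta\,z_a^j\,\Theta_{m-j,m'}=\delta_{jk},\quad 0\le j\le m,\qquad\quad \int\theta\,z_b^j\,\Theta_{m,m'-j}=0,\quad 0\le j\le m' .
\]
\end{lem}

\begin{proof}
Let $u$ be a linear combination of the listed functions in which $z_a^k\Theta_{m-k,m'}$ is present. It suffices to show that $\CD u\ne0$.

Let $k_a,k_b\ne0$ be the dual variables, and put $X=|k_a|^2$, $X'=|k_b|^2$. The Fourier transform of $z_a^j\Theta_{m-j,m'}$ is a non-zero multiple of
\[
(\nu_a\cdot k_a)^m(\nu_b\cdot k_b)^{m'}\,\partial_X^j\,\frac1{X^{m-j+2}\,X'^{\,m'+2}\,(X+X')} .
\]
It has a pole of order exactly $j+1$ at $X+X'=0$, and the same holds for $z_b^j\Theta_{m,m'-j}$. As $k>m'$, the highest pole of $\hat u$ cannot cancel.

On the other hand, $u=z_a^mz_b^{m'}\phi(t,t')$ is log-homogeneous and locally bounded. If $\CD u=0$, then $\phi$ is a polynomial in $t^{\pm1}$, $t'^{\pm1}$, $\log t$ and $\log t'$. In that case the radial factor of $\hat u$ is a polynomial in $X^{\pm1/2}$, $X'^{\pm1/2}$, $\log X$ and $\log X'$. Its continuation has no pole at $X=-X'$, which is a contradiction.
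\end{proof}

\subsection{Passage to the limit}
Let $F$ and $\bm$ refer to the old pairs. Let $\theta\in\plainC\infty_0((\R^3\setminus\{0\})^2)$ have weights $(-m,-m')$, and put $\theta_\rho=\rho^{-6}\theta(\,\cdot\,/\rho)$. We consider two cases:
\begin{align*}
\text{(A)}\quad&b_\rho=\rho^{-D}\int\beta_\bm\,\theta_\rho\,dr_adr_b,&&D=m+m';\\
\text{(B)}\quad&b_\rho=\rho^{-D}\int\beta_\bm\,(h_a+h_b)\theta_\rho\,dr_adr_b,&&D=m+m'+4 .
\end{align*}
In case (B) we assume that $\theta=\CD^{\sf T}\theta_0$, with $K$ large in terms of $F,\bm,m,m'$.

Recall that $\beta_\bm z^\bm$ is the term of degree $|\bm|$ and weights $\bm$ in the expansion of $\psi$ in the old pairs. By Lemmas \ref{lem:multi} and \ref{lem:g}, $b_\rho$ converges on $\Sigma_{p+2}^\circ$ to a limit $b_0$ as $\rho\to0$. In case (A), $b_0=\beta_{\bm,m,m'}\int\theta z_a^mz_b^{m'}$. In case (B), $b_0$ is the integral of $\theta$ against the coefficient of $z^\bm$ in \eqref{eq:g4}. No $\log\rho$ appears, because $\LL\Theta_{nn'}$ is a polynomial.

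\begin{lem}\label{lem:limit}
The limit \eqref{eq:Lambda} exists. In both cases $\Lambda(Fb_\rho)\to\Lambda(Fb_0)$ as distributions on $\mathcal W_{p+2}$.
\end{lem}

\begin{proof}
We may assume that the test function $\varphi$ has small support. Away from the marked points, $b_\rho$ has a majorant in $\plainL2(dx)$ by Lemma \ref{lem:multi}. Consider a neighbourhood of a marked point $c$, and put $\zeta=x-c$. Let $k$ be the order of the multipole in $F$ centred at $c$, with $k=0$ if there is none. Let $e=2$ if $c$ is a new centre, and $e=0$ otherwise.

If $c$ is not a centre, put $\tilde b_\rho=b_\rho$. If $c$ is a centre, we integrate over $(x,\zeta)$ instead of $(x,c)$, and we absorb into $b_\rho$ the function $\varphi$ and the factors of $F$ that are smooth at $c$. Since $f(x)$ does not depend on $\zeta$, only the component of weight $k$ in $\zeta$ contributes to the integral. Denote this component by $\tilde b_\rho$. We claim that
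\begin{equation}\label{eq:dom}
|\tilde b_\rho|\lesssim|\zeta|^{k-e-1/4}\qquad\text{uniformly in }\rho .
\end{equation}

First let $\zeta$ and all the $r_j$, $j\le p+2$, shrink by a common factor. This leads to the stratum $\Sigma_{p+2}\cap\{x=c\}$. If $c$ is a centre, then $x$ and the pair form one cluster, with centre of mass $x-2\zeta/3$, and we attach to it the frame of the pair. Expanding in this shift, and expanding the smooth factors, multiplies the terms by polynomials in $\zeta$. This does not lower the twist, and it keeps elementary terms elementary. The sum of the weights that we select is $|\bm|+m+m'+k$. By \eqref{eq:twist} in case (A), and by Lemma \ref{lem:g} in case (B), only terms of degree at least
\begin{equation}\label{eq:deep}
|\bm|+D+k-e
\end{equation}
contribute. Now we apply Lemma \ref{lem:multi}, always with the old pairs at the smallest scale, and extract the term of degree $|\bm|$ in that scale. A loss of $1/4$ in the exponents absorbs the logarithms.

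\textit{The region $|\zeta|\ge C\rho$.} The other two scales are $\rho\ll|\zeta|$. The expansion in $|\zeta|$ starts at the degree \eqref{eq:deep}. The expansion in $\rho/|\zeta|$ starts at the degree $|\bm|+D$, without a logarithm, because $b_\rho$ converges. This gives \eqref{eq:dom}.

\textit{The region $|\zeta|\le C\rho$, where $c$ is not a new centre.} The largest scale is $\rho$, and the expansion in it starts at the degree \eqref{eq:deep}. If $|\zeta|\ll\rho$, there is also the scale $|\zeta|/\rho$. The corresponding stratum is $\Sigma_p\cap\{x=c\}$, so by \eqref{eq:twist} this expansion starts at the degree $|\bm|+k$. Thus $|\tilde b_\rho|\lesssim\rho^{k-1/4}(|\zeta|/\rho)^{k-1/4}$.

\textit{The region $|\zeta|\le C\rho$, where $c$ is a new centre,} say $c=R_a$. We estimate the integrand before the integration in $r_a$, keeping only its component of weight $m$ under joint rotations of $\zeta$ and $r_a$. The integration in $r_b$ already removes the terms described in Lemma \ref{lem:g}(1). Let $\delta$ be the distance from $x$ to the nearer electron of the pair $a$. If $\delta\ll\rho$, there is the additional scale $\delta/\rho$, in which the expansion starts at the degree $|\bm|$. We obtain the bound $\rho^{-e-1/4}(\delta/\rho)^{-1/4}$. Its average over $|r_a|\lesssim\rho$ is $O(\rho^{-e-1/4})$. This completes the proof of \eqref{eq:dom}.

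Thus $F\tilde b_\rho$ is $O(|\zeta|^{-5/4})$ at an old centre and $O(|\zeta|^{-9/4})$ at a new one. Both majorants are integrable in $\zeta$, and $f$ is locally integrable in $x$. At the other marked points the majorant $|\zeta|^{-1/4}$ is square integrable. The convergence now follows from Lebesgue's theorem. The same argument without the new pairs gives \eqref{eq:dom}, with $e=0$, for $\beta_\bm$ itself. Hence the limit \eqref{eq:Lambda} exists.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mult}}
Assume that $\Lambda(F\beta_\bm)=0$ for all $\bm\in\{0,\dots,\mu\}^p$. For $p=0$ and $F=1$ this is the equation $\Psi f=0$. It suffices to show that for even $k>\mu+2$,
\begin{equation}\label{eq:ind}
\Lambda(FM_{a,k}\,\beta_{\bm,n,n'})=0,\qquad 0\le n,n'\le\mu .
\end{equation}
The electrons of the new pairs are free with respect to $\Sigma_p$, so the assumption gives $\Lambda(Fb_\rho)=0$ in both cases (A) and (B). By Lemma \ref{lem:limit}, case (A) yields
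\begin{equation}\label{eq:zero}
\Lambda(F\beta_{\bm,m,m'})=0\qquad\text{for all }m,m'\ge0 .
\end{equation}

In case (B) take $m=n+2+k$, $m'=n'+2$, and the function $\theta$ from Lemma \ref{lem:test}. In \eqref{eq:g4} it removes the terms with $c_{\bm,n,n'}$, and the terms of $U^{(0)}$ that contain neither $z_a$ nor $z_b$. It also removes all the multipoles of the new pairs except $M_{a,k}$. The remaining terms of $U^{(0)}$ do not depend on $x$. Hence
\[
b_0=c_kM_{a,k}\,\tilde\beta_{\bm,n+2,n'+2}+b_0',
\]
where $b_0'$ is a combination of the functions $\beta_{\bm',j,j'}$, $\bm'\le\bm$, with smooth coefficients depending only on $\eta$. By \eqref{eq:zero}, $\Lambda(Fb'_0)=0$. Therefore $\Lambda(FM_{a,k}\tilde\beta_{\bm,n+2,n'+2})=0$.

By \eqref{eq:tilde}, $\tilde\beta_{\bm,n+2,n'+2}$ is a non-zero multiple of $u_{22}\,\beta_{\bm,n,n'}$, plus terms with smaller $n+n'$ whose coefficients depend only on $\eta$. Since $u_{22}\ne0$ on $\mathcal W_{p+2}$, induction on $n+n'$ gives \eqref{eq:ind}. \qed

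\section{Proof of Theorem \ref{thm:main}}\label{sect:proof}

\subsection{The algebra of multipliers}
For $j=1,\dots,4$ put
\[
A_j=R_{2j-1},\qquad u_j(x)=\frac{\overline{\nu_{2j-1}}\cdot(x-A_j)}{|x-A_j|^2},\qquad v_j=u_j^2,
\]
so that $M_{2j-1,k+2}=v_jM_{2j-1,k}$. Each $v_j$ is unbounded. Nevertheless the algebra $\C[v]$ generated by them contains many bounded functions.

\begin{lem}\label{lem:alg}
For almost all $(A_1,\dots,A_4)$ the following holds. The coordinates of $x$ are rational functions of $v_1,\dots,v_4$. For every $K$ and every finite set $Z\subset\R^3$ containing the points $A_j$, there is a non-zero $q\in\C[v]$ which is $O(|x-c|^K)$ at each $c\in Z$ and $O(|x|^{-K})$ at infinity.
\end{lem}

\begin{proof}
Let the triangle $A_1A_2A_3$ have circumcentre $O$, circumradius $\varrho$ and unit normal $\mathbf n$. The three complex cones $(x-A_j)\cdot(x-A_j)=0$ meet transversally at the two points $O\pm i\varrho\,\mathbf n$. For almost all triangles the numerators of $u_1,u_2,u_3$ do not vanish there, as one sees by rotating the triangle. Then $1/u_1,1/u_2,1/u_3$ are local coordinates centred at each of the two points. Hence a generic fibre of the map $(v_1,v_2,v_3)$ on $\C^3$ is finite and has at least $2\cdot2^3=16$ points.

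Fix such a fibre. For almost all $A_4$ the function $v_4$ takes distinct values on it, since for distinct $x$ the functions $A_4\mapsto v_4(x)$ have distinct complex polar sets. So $v_4$ generates the field $\C(x)$ over $\C(v_1,v_2,v_3)$, and its degree is at least $16$. This proves the first claim. It also shows that the monomials $v_1^{a_1}v_2^{a_2}v_3^{a_3}v_4^{a_4}$ with $K\le a_1,a_2,a_3\le n$ and $0\le a_4\le15$ are linearly independent. They span a space of dimension $16n^3+O(n^2)$, and they are all $O(|x|^{-K})$ at infinity.

We count the linear conditions on an element $q$ of this space. With $\zeta=x-A_1$, the terms of $q$ of degree $<K$ at $A_1$ lie in the span of the functions $v_1^i\,P(\zeta)$, where $i\le n$ and $P$ is a polynomial of degree $<2i+K$. Since $|\zeta|^4v_1^i=(\overline{\nu_1}\cdot\zeta)^2v_1^{i-1}$, for $i\ge1$ we may take $P$ modulo $|\zeta|^4$. This leaves $8i^2+O(i)$ dimensions for each $i$. So the point $A_1$ imposes at most $\frac83n^3+O(n^2)$ conditions, and so do $A_2$ and $A_3$. The other points of $Z$, including $A_4$, impose $O(1)$ conditions. The total is $8n^3+O(n^2)$, so a non-zero solution exists for large $n$.
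\end{proof}

\begin{lem}\label{lem:peak}
Let $A_1,\dots,A_4$ be as in Lemma \ref{lem:alg}. There are non-empty open sets $\mathcal O,\mathcal O'\subset\R^3$ with the following property. For all $y_0\in\mathcal O$ and $\xi\in\mathcal O'$ there is a bounded function $\Phi\in\C[v]$, smooth near $y_0$, such that
\[
\re\Phi\le0\ \text{ on }\R^3,\qquad\Phi(y_0)=0,\qquad\nabla\Phi(y_0)=i\xi .
\]
\end{lem}

\begin{proof}
Multiply a function from Lemma \ref{lem:alg}, with $K$ large, by the square of a common denominator of the coordinates of $x$. We obtain $q\ne0$ such that for every quadratic polynomial $P$ the function $qP$ belongs to $\C[v]$ and tends to zero at the $A_j$ and at infinity. Normalize it so that $\max|q|=q(y_1)=1$. Then $\nabla q(y_1)=i\xi_1$ with a real vector $\xi_1$. Choose $\varepsilon>0$ with $\varepsilon|x-y_1|^2|q|\le1/2$, and put
\[
\Phi_w=q\,\big(1-\varepsilon|x-y_1|^2+w\cdot(x-y_1)\big),\qquad w\in\C^3 .
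\]
The function $\re\Phi_0$ attains its maximum only at $y_1$, and this maximum is non-degenerate. So for small $w$ the only critical point of $\re\Phi_w$ near $y_1$ is its global maximum. For $(y_0,\xi)$ near $(y_1,\xi_1)$, the linear equation $\nabla\Phi_w(y_0)=i\xi$ has a small solution $w$. Take $\Phi=\Phi_w-\Phi_w(y_0)$.
\end{proof}

\subsection{The cusp}
By Theorem \ref{thm:nonvan} there are $\bm\in\N_0^8$ and $m_9$ with $\beta_{\bm,m_9}\not\equiv0$. Write $\beta(x,y)$ for $\beta_\bm$, suppressing the eight centres and the other free electrons. By Lemmas \ref{lem:multi} and \ref{lem:words}, $\beta$ has an expansion $\sum_{d\ge0}b_d$ in the variable $r_9=(x-y)/\sqrt2$. Each $b_d$ is a finite combination of log-homogeneous functions of $r_9$ containing finitely many spherical harmonics, and its coefficients are analytic on $\Sigma_9^\circ$.

Terms of twist one come only from the words $\Omega P_d$. Hence the component of $b_{m_9+1}$ of weight $m_9$ equals
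\[
\alpha\,s_{0,m_9}\,\beta_{\bm,m_9}\,|r_9|z_9^{m_9}+\text{a polynomial}.
\]
So not all the $b_d$ are polynomials in $r_9$. Let $b_n$ be the first one which is not, and let $j$ be the largest integer for which $b_*=\LL^jb_n$ is not. By analyticity, $b_*$ fails to be a polynomial at almost every point of $\Sigma_9$. At such a point its Fourier transform is analytic outside the origin and non-zero almost everywhere.

\subsection{Proof of Theorem \ref{thm:main}}
By \eqref{eq:factor} we have to show that $\Psi f=0$ implies $f=0$.

Let $\mathrm d(x)$ be the distance from $x$ to the marked points other than $y$, capped at $1$. For $x$ away from $y$, Lemma \ref{lem:one} and Cauchy's estimates on the scale $\mathrm d(x)$ give
\begin{equation}\label{eq:far}
|\partial_y^m\beta(x,y)|\lesssim\mathrm d(x)^{-|\bm|-|m|}\varrho(x),\qquad\varrho\in\plainL2(\R^3)\cap\plainL\infty(\R^3).
\end{equation}
Near a nucleus or a free electron $c$ we also have $|\beta|\lesssim|x-c|^{-1/4}$, by \eqref{eq:dom}.

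Fix an even $k>|\bm|+2$ and put $F_*=M_{1,k}M_{3,k}M_{5,k}M_{7,k}$. We claim that for almost all centres,
\begin{equation}\label{eq:point}
\int f(x)\,F_*(x)\,q(x)\,\beta(x,y)\,dx=0
\end{equation}
whenever $q\in\C[v]$ and $F_*q=O(|x-R_i|^{|\bm|})$ at all eight centres. Indeed, for polynomials of a given degree the last requirement is a finite linear system whose coefficients are analytic in the centres. For almost all centres its rank is maximal, in every degree. Then each solution extends to an analytic family of solutions. Its coefficients can be absorbed into the test function in \eqref{eq:Lambda}. By the above bounds, the integral in \eqref{eq:point} converges absolutely and is continuous in $\eta$. So \eqref{eq:point} follows from Theorem \ref{thm:mult}.

Fix the centres and the free electrons other than $y$ in such a way that \eqref{eq:point} and Lemma \ref{lem:alg} hold, and $b_*$ is not a polynomial for almost all positions $y_0$ of the ninth centre. Almost every choice will do. Let $K\ge n+4$ be even. By Lemma \ref{lem:alg} there is a non-zero $F_0\in F_*\C[v]$ with $|F_0|\lesssim\mathrm d^{|\bm|+K}$. Let $y_0\in\mathcal O$ be a Lebesgue point of $f$ at which $F_0\ne0$ and $b_*$ is not a polynomial. Almost every point of $\mathcal O$ is of this kind.

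Take $\xi\in\mathcal O'$ and the function $\Phi$ from Lemma \ref{lem:peak}. It is bounded, so \eqref{eq:point} holds with $F_0\Phi^l$ in place of $F_*q$ for every $l$. Summing the exponential series, we see that it holds with $F_0e^{\lambda\Phi}$. Let $\varphi=\Delta^{K/2}\varphi_0$ with $0\ne\varphi_0\in\plainC\infty_0(\R^3)$, and put
\[
J_\lambda(x)=\lambda^{n+3}(\log\lambda)^{-j}\int\beta(x,y)\,\varphi\big(\lambda(y-y_0)\big)\,dy .
\]
Then for all large $\lambda$,
\begin{equation}\label{eq:final}
\lambda^3\int f(x)F_0(x)\,e^{\lambda\Phi(x)}J_\lambda(x)\,dx=0 .
\end{equation}

Outside a small ball centred at $y_0$, integration by parts and \eqref{eq:far} give $|F_0J_\lambda|\lesssim\lambda^{n-K}\varrho$. So this region contributes $O(\lambda^{-1})$ to \eqref{eq:final}.

Inside the ball put $x=y_0+u/\lambda$. The terms $b_d$, $d<n$, are smooth functions of $(x,y)$, and $\varphi$ annihilates polynomials of degree $<K$. Therefore
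\[
J_\lambda(y_0+u/\lambda)\to J(u)=\frac{(-1)^j}{j!}\int b_*\Big(\frac{u-u'}{\sqrt2}\Big)\varphi(u')\,du',
\]
locally uniformly in $u$. For large $|u|$ apply Lemma \ref{lem:multi} with the scales $\lambda^{-1}\ll\delta=|x-y_0|$, the eight pairs being at a still smaller scale. The function $\lambda^{-n}(\log\lambda)^jJ_\lambda$ is $O(\delta^n|\log\delta|^j)$ for fixed $\lambda\delta$, and it is $O((\lambda\delta)^{-K})$ for fixed $\delta$. Hence
\[
|J_\lambda(y_0+u/\lambda)|\lesssim(1+|u|)^{n-K}\le(1+|u|)^{-4}.
\]

Moreover, $|e^{\lambda\Phi}|\le1$ and $e^{\lambda\Phi(y_0+u/\lambda)}\to e^{i\xi\cdot u}$. As $y_0$ is a Lebesgue point, \eqref{eq:final} gives in the limit
\[
f(y_0)F_0(y_0)\int e^{i\xi\cdot u}J(u)\,du=0 .
\]
For $\xi\ne0$ the integral is a non-zero multiple of $\hat b_*(-\sqrt2\,\xi)\,\hat\varphi(-\xi)$, and so it does not vanish for almost all $\xi\in\mathcal O'$. Thus $f(y_0)=0$, that is, $f=0$ almost everywhere on $\mathcal O$.

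Finally, translate the centres and the free electrons by a vector $a\in\R^3$. Lemma \ref{lem:peak} then holds with the set $\mathcal O+a$. By Fubini's theorem, the initial configuration can be chosen so that almost all of its translates are admissible. Hence $f=0$ almost everywhere on $\mathcal O+a$ for almost all $a$, and so $f=0$. \qed

\end{document}
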